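\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Circle}{\mathbb{T}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Def}{\operatorname{def}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\raj}{{\restriction}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
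\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\da{\mathop{\mathpalette\Ind{}}\nolimits}
\def\notind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0
\hbox to 0pt{\mathchardef\nn=12854\hss$#1\nn$\kern1.4\wd0\hss}
\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0 \hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\nda{\mathop{\mathpalette\notind{}}\nolimits}

\begin{document}

\title[Categoricity of uncountable continuous theories]{Categoricity of continuous theories in uncountable languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete theory $T$ in continuous first order logic, in a
language of any size, which is categorical in one density character greater
than $\abs{T}$ is categorical in all of them, and that all its models of
density greater than $\abs{T}$ are saturated. This extends Shelah's
categoricity theorem to metric structures, for which the countable case is due
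to Ben Yaacov and to Shelah and Usvyatsov. Neither isolated types nor weakly
minimal formulas are available here. We replace both by a measure of
dependence, which we use to build dominated models in superstable continuous
theories. We close with examples showing that the bound $\abs{T}$ is sharp and
that the two classical tools are indeed missing.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical categoricity theorems for first order logic. Morley
\cite{Mo} showed that a countable theory categorical in one uncountable
cardinal is categorical in all of them, and asked about uncountable languages.
Shelah \cite{Sh74} answered that a theory $T$ of any size which is categorical
in one cardinal above $\abs{T}$ is categorical in every cardinal above
$\abs{T}$. For complete metric structures, where size means density character,
the first theorem was proved by Ben Yaacov \cite{BY05} and by Shelah and
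Usvyatsov \cite{SU}, and a version for homogeneous classes with countable
L\"owenheim--Skolem number was given by Hirvonen and Hyttinen \cite{HH09}.

This paper proves the second theorem for metric structures: \emph{if a complete
continuous theory $T$ is categorical in some density character
$\lambda>\abs{T}$, then every model of $T$ of density greater than $\abs{T}$ is
saturated, and so $T$ is categorical in every density greater than $\abs{T}$}
(Theorem~\ref{thm:main}). Uncountable languages appear as soon as one names a
nonseparable set of parameters, or lets an uncountable group or a nonseparable
algebra of operators act on a structure. The problem goes back at least to
2006, when it was the subject of a talk by Usvyatsov \cite{Us}. The abstract of
that talk contains no precise statement, and we know of no proof in the
literature. The recent eventual categoricity theorem for abstract elementary
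classes \cite{OAI} does not apply, since complete metric structures are not
closed under unions of chains, and it is not concerned with cardinals as small
as $\abs{T}^+$.

The classical proofs share a plan, which we also follow. From a large model
that omits a type one extracts a long indiscernible sequence, stretches it, and
closes the result to a model without realising the type. The difficulty lies in
the last step. For countable theories, categoricity gives $\omega$-stability,
and one uses isolated types. In an uncountable categorical theory isolated
types need not be dense, and Shelah works with a weakly minimal formula instead
(see also \cite{La}). In the metric setting this fails too: the theory of
Hilbert spaces is categorical but interprets no infinite discrete structure
\cite{Ha}.

What we use in their place is the idea, developed by Hirvonen and Hyttinen in
\cite{HH}, of measuring dependence by the distance from a type to its free
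extension. Under superstability a type need not be free over a finite set, but
for every $\e>0$ it is within $\e$ of being so. In the unperturbed form needed
here, $\e$-independence and this description of superstability go back to Ben
Yaacov \cite{BY05,BY06}. Our starting point is that dependence of size greater
than $\e$ is an open condition. By the Baire category theorem there are then
densely many types which, for every $\e$, have a whole neighbourhood that is
$\e$-independent over a single finite set. We show that over a sufficiently
rich model these types do the work of isolated ones, and that in a categorical
theory every model of density greater than $\abs{T}$ is rich enough.

Some further ingredients have known ancestors. For countable discrete stable
theories, dominated models come from Lachlan's locally atomic models
\cite{Lac}. Our rich models play a role like that of the na-substructures of
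Shelah and Buechler \cite{SB}. They are defined through uniform convergence of
definitions of types, which is the convergence of canonical bases studied in
\cite{BBH}, and we find them by using pairs of models in the manner of Poizat
\cite{Po}. We make no claim about categoricity in $\abs{T}$ itself, nor about
the frameworks of \cite{BY05} and \cite{SU}, which are wider than continuous
first order logic.

In section~\ref{sec:pre} we fix notation and list the properties of forking
that we need. Section~\ref{sec:measuring} introduces $\e$-independence and our
substitute for isolated types. In section~\ref{sec:large} we study large types,
which stand in for long indiscernible sequences, and rich models. The main
technical result, the existence of dominated models, is proved in
section~\ref{sec:dom}. In section~\ref{sec:omit} we show that an omitted type
has an extension which is independent of the Morley sequences of a large type.
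Section~\ref{sec:em} derives superstability from categoricity, and in
section~\ref{sec:transfer} we put the pieces together. The final
section~\ref{sec:ex} contains the examples.

\section{Conventions and prerequisites}\label{sec:pre}

We use continuous first order logic as in \cite{BBHU,BU}. We fix a complete
theory $T$, possibly many-sorted, and write $\kappa=\abs{T}$ for the number of
its symbols and sorts plus $\aleph_0$. Metrics and formulas take values in
$[0,1]$, and some set of $\kappa$ formulas is uniformly dense among all
formulas. We assume that some sort is not compact. Then $T$ has models of every
density $\geq\kappa$, while otherwise it has no model of density $>\kappa$.

We work in a monster model $\M$. Sets are small subsets of $\M$ and models are
complete elementary submodels. The letters $a,b,c,e$ denote finite tuples,
which carry the maximum metric, and $AB$ stands for $A\cup B$. The density
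character of $A$ is $\norm{A}$. Types over a set and over its closure are the
same thing, so a bound on the cardinality of a parameter set may always be read
as a bound on its density.

The space $S_x(A)$ of types in the finite tuple of variables $x$ carries the
compact logic topology and the metric
$$d(p,q)=\min\{d(a,b):a\models p,\ b\models q\}.$$
We write $S(A)$ for the union of the spaces $S_x(A)$. The words open, closed
and dense refer to the logic topology, unless we add `metrically'. The theory
is \emph{$\mu$-stable} if each $S_x(A)$ has metric density $\leq\mu$ whenever
$\abs{A}\leq\mu$, and \emph{stable} if it is $\mu$-stable for some
$\mu\geq\kappa$. A model $N$ is \emph{$\mu$-saturated} if it realises all types
over its subsets of size $<\mu$, and \emph{saturated} if it is
$\norm{N}$-saturated. A back-and-forth argument on dense subsets shows that
saturated models of the same density are isomorphic.

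\begin{fact}[{\cite[\S14]{BBHU}, \cite[\S\S7--8]{BU}}]\label{fact:fork}
If $T$ is stable, the nonforking relation $\da$ is invariant and symmetric, has
finite character, is unchanged when sets are replaced by their closures, and
satisfies the following.
\begin{itemize}
\item[(i)] (transitivity) $A\da_CBD$ if and only if $A\da_CB$ and
$A\da_{CB}D$.
\item[(ii)] (extension) For all $A,B,C$ there is $A'\equiv_CA$ with
$A'\da_CB$.
\item[(iii)] (local character) For all $a$ and $A$ there is $C\subseteq A$ with
$\abs{C}\leq\kappa$ and $a\da_CA$.
\item[(iv)] (closedness) For $C\subseteq A$ the set $\{\tp(a/A):a\da_CA\}$ is
closed in $S_x(A)$.
\item[(v)] (nondividing) If $a\da_Cb$ and $(b_i)_{i<\omega}$ is
$C$-indiscernible with $b_0=b$, then there is $a'$ such that $a'b_i\equiv_Cab$
for all $i$.
\item[(vi)] (definability) If $M$ is a model, $p\in S_x(M)$ and $\varphi(x,y)$
is an $M$-definable predicate, then there is an $M$-definable predicate
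$\Def_p\varphi(y)$ such that $\varphi(a,b)=\Def_p\varphi(b)$ whenever
$a\models p$ and $a\da_Mb$. In particular, types over models are stationary.
\item[(vii)] If $M$ is a model and $a\da_Ma$, then $a\in M$.
\end{itemize}
\end{fact}

Let $T$ be stable, $M$ a model and $p\in S_x(M)$. For any set $B$ we write
$p|B$ for the restriction to $B$ of the nonforking extension of $p$ to $MB$. By
moving a pair of realisations so that it becomes independent of $B$ over $M$,
we see that
\begin{equation}\label{eq:contract}
d(p|B,q|B)\leq d(p,q)\qquad\text{for all }p,q\in S_x(M).
\end{equation}
A \emph{Morley sequence} of $p$ over $A\supseteq M$ is a sequence $(b_i)$ with
$b_i\models p|Ab_{<i}$ for all $i$. It is indiscernible over $A$. We write
$p^{(n)}$ for the type over $M$ of such a sequence of length $n$. We call $p$
\emph{nonalgebraic} if it is not realised in $M$. In that case, by (vii), its
nonforking extensions to larger models are nonalgebraic, and the members of a
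Morley sequence of $p$ lie at a fixed positive distance from each other.

\section{Measuring forking}\label{sec:measuring}

In this section $T$ is stable. We define $\e$-independence, record its basic
properties, and use it to find the types that will replace isolated types.
Lemmas \ref{lem:basic} and \ref{lem:ss} are essentially known (compare
\cite{BY05,BY06,HH}), but the proofs are short and we include them.

\begin{definition}\label{def:eind}
For $\e>0$ we write $a\da^\e_AB$ if there is $a'$ such that $d(a,a')\leq\e$ and
$a'\da_AB$.
\end{definition}

When $A\subseteq B$ and $A$ is a model, \eqref{eq:contract} shows that the
infimum of such $\e$ agrees, up to a factor of $2$, with the distance from
$\tp(a/B)$ to the free extension of $\tp(a/A)$. So this is a version of the
measure of \cite{HH}, with trivial perturbations.

\begin{lemma}\label{lem:basic}
Let $A\subseteq B$ and $\e>0$.
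\begin{itemize}
\item[(i)] If $A\subseteq A'\subseteq B'\subseteq B$ and $a\da^\e_AB$, then
$a\da^\e_{A'}B'$.
\item[(ii)] $a\da_AB$ if and only if $a\da^\delta_AB$ for all $\delta>0$.
\item[(iii)] The set $\{\tp(a/B):a\da^\e_AB\}$ is closed in $S_x(B)$.
\item[(iv)] If $a\nda^\e_AB$, then $a\nda^\e_AB_0$ for some finite
$B_0\subseteq B$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from transitivity. (ii) follows from Fact~\ref{fact:fork}(iv),
since metric convergence implies convergence in the logic topology. The set in
(iii) is a continuous image of the compact set
$\{\tp(aa'/B):d(a,a')\leq\e,\ a'\da_AB\}$.

(iv): For finite $B_0\subseteq B$, the sets
$\{\tp(a'/Ba):d(a,a')\leq\e,\ a'\da_AB_0\}$ form a downward directed family of
closed sets. If none of them is empty, they have a common point, and it
witnesses $a\da^\e_AB$.
\end{proof}

\begin{definition}\label{def:ss}
A stable theory is \emph{superstable} if for all $a$, $A$ and $\e>0$ there is a
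finite $F\subseteq A$ with $a\da^\e_FA$.
\end{definition}

By Lemma~\ref{lem:basic}(i) and (iv), this holds if and only if for no $\e>0$
there is an \emph{$\e$-forking chain}, by which we mean a tuple $a$ and finite
sets $F_0\subseteq F_1\subseteq\cdots$ such that $a\nda^\e_{F_n}F_{n+1}$ for
all $n<\omega$.

\begin{lemma}\label{lem:ss}
Assume $T$ is superstable.
\begin{itemize}
\item[(i)] For all $a$ and $A$ there is a countable $C\subseteq A$ with
$a\da_CA$.
\item[(ii)] Let $N$ be the closure of the union of an increasing chain of
models $(M_n)_{n<\omega}$. Then the types that do not fork over some $M_n$ are
metrically dense in $S_x(N)$.
\item[(iii)] If $T$ is $\kappa$-stable, then it is $\mu$-stable for all
$\mu\geq\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): Take the union of finite sets $F_n\subseteq A$ with $a\da^{1/n}_{F_n}A$,
and use Lemma~\ref{lem:basic}(i) and (ii).

(ii): Apply the definition to $A=\bigcup_nM_n$. The finite set $F$ lies in some
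$M_n$.

(iii): It is enough to consider a set $A$ of size $\leq\mu$ which is dense in a
model $M$. For each finite $F\subseteq A$ choose a model $M_F$ of density
$\leq\kappa$ with $F\subseteq M_F\subseteq M$. By \eqref{eq:contract}, the types
in $S_x(M)$ that do not fork over $M_F$ form a set of metric density
$\leq\kappa$. There are at most $\mu$ such sets, and by superstability their
union is metrically dense.
\end{proof}

The point of the next definition is that one finite set has to work for a whole
neighbourhood.

\begin{definition}\label{def:tight}
A type $p\in S_x(A)$ is \emph{tight} if for every $\e>0$ there are a finite
$F\subseteq A$ and an open neighbourhood $V$ of $p$ such that $c\da^\e_FA$
whenever $\tp(c/A)\in V$.
\end{definition}

\begin{lemma}\label{lem:tight}
If $T$ is superstable, then for every $A$ the tight types are dense in
$S_x(A)$.
\end{lemma}

\begin{proof}
Let $O_\e$ be the set of types for which the required $F$ and $V$ exist for the
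given $\e$. It is open, so by the Baire category theorem it is enough to show
that it is dense. Suppose that $U_0$ is a nonempty open set disjoint from
$O_\e$, and put $F_0=\emptyset$.

Assume that a nonempty open $U_n\subseteq U_0$ and a finite $F_n\subseteq A$
have been chosen. Since $U_n\not\subseteq O_\e$, there is $c$ with
$\tp(c/A)\in U_n$ and $c\nda^\e_{F_n}A$. By Lemma~\ref{lem:basic}(iv) there is
a finite $F_{n+1}$ with $F_n\subseteq F_{n+1}\subseteq A$ and
$c\nda^\e_{F_n}F_{n+1}$. By Lemma~\ref{lem:basic}(iii) the last property
defines an open subset of $S_x(A)$. Let $U_{n+1}$ be an open neighbourhood of
$\tp(c/A)$ whose closure lies both in this subset and in $U_n$.

By compactness $\bigcap_nU_n$ contains a type. A realisation of it forms an
$\e$-forking chain with the sets $F_n$, a contradiction.
\end{proof}

\section{Large types and rich models}\label{sec:large}

The two definitions of this section make sense in any stable theory. In the
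lemmas we assume that $T$ is superstable and $\kappa$-stable, and hence
$\mu$-stable for all $\mu\geq\kappa$. Rather than look for indiscernible
sequences inside a given model, we work with an approximate form of the
property that their average types would have.

\begin{definition}\label{def:large}
Let $N$ be a model and $\mu$ an infinite cardinal. A type $p\in S_x(N)$ is
\emph{$\mu$-large} if for every $B\subseteq\M$ with $\abs{B}\leq\mu$ and every
$\eta>0$ there is $b\in N$ with $d(\tp(b/B),p|B)<\eta$. We say \emph{large} for
$\aleph_0$-large.
\end{definition}

The inequality says that $b$ is at distance less than $\eta$ from some
realisation of $p|B$ in $\M$.

\begin{lemma}\label{lem:large}
Let $N$ be a model and $p\in S_x(N)$.
\begin{itemize}
\item[(i)] The $\mu$-large types form a metrically closed subset of $S_x(N)$.
\item[(ii)] If $p$ does not fork over a model $M\subseteq N$, and $N$ contains
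a Morley sequence of $p|M$ over $M$ of length $\mu^+$, then $p$ is $\mu$-large.
\item[(iii)] If $\mu\geq\kappa$, then in Definition~\ref{def:large} it is
enough to consider sets $B\subseteq N$.
\item[(iv)] If $\mu\geq\kappa$ and $p$ is $\mu$-large, then so is every
$p^{(n)}$.
\item[(v)] If every type over $N$ is $\mu$-large, then $N$ is
$\mu^+$-saturated.
\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from \eqref{eq:contract}. In (ii)--(iv) let $\abs{B}\leq\mu$ and
$\eta>0$.

(ii): Let $(b_i)_{i<\mu^+}$ be the sequence. Applying Lemma~\ref{lem:ss}(i) to
each finite tuple from $B$, we find $i<\mu^+$ with $B\da_{Mb_{<i}}b_i$. Since
$b_i\da_Mb_{<i}$, we get $b_i\da_MB$, so $b_i\models p|B$.

(iii): Choose a model $M\subseteq N$ of density $\leq\mu$ such that $B\da_MN$
and $p$ does not fork over $M$. By assumption there are $b\in N$ and
$b^*\models p|M$ with $d(b,b^*)<\eta$. By extension we may assume
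$b^*\da_{Mb}B$. Then $B\da_Mbb^*$, and so $b^*\models p|B$.

(iv): We may assume that $B$ contains a model $M\subseteq N$ of density
$\leq\kappa$ over which $p$ does not fork. Choose successively $b_i\in N$ and
$b^*_i\models p|Bb^*_{<i}$ with $d(b_i,b_i^*)<\eta$, for $i<n$. Then
$(b^*_i)_{i<n}$ is a Morley sequence of $p|M$ over $B$, so it realises
$p^{(n)}|B$.

(v): Let $A\subseteq N$, $\abs{A}\leq\mu$ and $q\in S_x(A)$. We find $b_n\in N$
and $c_n\models q$ with $d(b_n,c_n)<2^{-n}$. For $n=0$ use any extension of $q$
to $N$. Given $b_n$ and $c_n$, use the $\mu$-largeness of $\tp(c_n/N)$ to choose
$b_{n+1}$ and $c_{n+1}$ so that in addition $c_{n+1}\equiv_{Ab_n}c_n$. Then
$d(b_n,b_{n+1})<2^{-n}+2^{-n-1}$. So the $b_n$ converge in $N$, and their limit
is also the limit of the $c_n$, whence it realises $q$.
\end{proof}

\begin{lemma}\label{lem:reflect}
Let $\mu\geq\kappa$, let $N$ be a model and let $A\subseteq N$ with
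$\abs{A}\leq\mu$. There is a model $M$ of density $\leq\mu$ with
$A\subseteq M\subseteq N$ such that for every $b\in N$ the nonforking extension
of $\tp(b/M)$ to $N$ is $\mu$-large. In particular, if $\norm{N}>\mu$, then
there is a nonalgebraic $\mu$-large type over $N$.
\end{lemma}

\begin{proof}
For $r\in S(N)$ and rational $\eta>0$, call a set $C\subseteq N$ of size
$\leq\mu$ an \emph{obstruction} for $(r,\eta)$ if no $b\in N$ satisfies
$d(\tp(b/C),r|C)<\eta$. We build an increasing chain of models $M_n\subseteq N$
of density $\leq\mu$, with $A\subseteq M_0$. Given $M_n$, use $\mu$-stability
and \eqref{eq:contract} to choose a set $D_n\subseteq S(N)$ of size $\leq\mu$
which is a metrically dense subset of the set of types that do not fork over
$M_n$. Let $M_{n+1}$ contain an obstruction for each pair $(r,\eta)$ with
$r\in D_n$ that has one. Let $M$ be the closure of $\bigcup_nM_n$.

Now let $b\in N$, let $p$ be the nonforking extension of $\tp(b/M)$ to $N$, and
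let $\eta>0$ be rational. By Lemma~\ref{lem:ss}(ii) there are $n$ and
$r\in D_n$ with $d(\tp(b/M),r|M)<\eta$. The tuple $b$ shows that no subset of
$M$ is an obstruction for $(r,\eta)$, so this pair has no obstruction at all.
Also $d(p,r)<\eta$ by \eqref{eq:contract}. Hence for every $C\subseteq N$ of
size $\leq\mu$ there is $b'\in N$ with $d(\tp(b'/C),p|C)<2\eta$. By
Lemma~\ref{lem:large}(iii), $p$ is $\mu$-large. For the last claim take
$b\in N\setminus M$.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $\mu\geq\kappa$ and $\aleph_0\leq\nu<\mu$. Every set of size $\leq\mu$ is
contained in a model $N$ of density $\leq\mu$ over which all types are
$\nu$-large.
\end{lemma}

\begin{proof}
Build an increasing chain of models $M_n$ of density $\leq\mu$, with $M_0$
containing the given set, so that $M_{n+1}$ contains a Morley sequence over
$M_n$ of length $\nu^+$ for each member of a metrically dense subset of
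$S(M_n)$. Let $N$ be the closure of the union. By Lemmas \ref{lem:large}(ii)
and \ref{lem:ss}(ii) the $\nu$-large types are metrically dense in $S(N)$, and
Lemma~\ref{lem:large}(i) finishes the proof.
\end{proof}

We cannot expect all types to be large over a model that is merely handed to
us. It will be enough that they can be approximated by large types in a much
weaker sense.

\begin{definition}\label{def:rich}
A model $N$ is \emph{rich} if for every $q\in S_y(N)$, all $N$-definable
predicates $\psi_1(y,z),\dots,\psi_m(y,z)$ and every $\eta>0$ there is a large
$r\in S_y(N)$ such that
$$\sup_z\,\abs{\Def_r\psi_j(z)-\Def_q\psi_j(z)}<\eta\qquad(j=1,\dots,m).$$
\end{definition}

\begin{corollary}\label{cor:smallrich}
If $\kappa$ is uncountable, then every set of size $\leq\kappa$ is contained in
a rich model of density $\leq\kappa$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:exist} with $\mu=\kappa$ and $\nu=\aleph_0$, and take
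$r=q$.
\end{proof}

\section{Finding dominated models}\label{sec:dom}

In this section we only assume that $T$ is superstable. We show that over a
rich model, realising a tight type creates no new dependence. First we check
that the approximation in Definition~\ref{def:rich} passes to Morley sequences.

\begin{lemma}\label{lem:morley}
Let $N$ be rich, $q\in S_y(N)$ and $\eta>0$, and let $\Theta$ be a finite set
of formulas $\theta(y_0,\dots,y_{k-1},z)$. There is a large $r\in S_y(N)$ such
that
$$\abs{\theta(e_0,\dots,e_{k-1},a)-\theta(b_0,\dots,b_{k-1},a)}<\eta$$
whenever $\theta\in\Theta$, $a\in\M$, and $(e_i)$ and $(b_i)$ are Morley
sequences over $Na$ of $r$ and $q$ respectively.
\end{lemma}

\begin{proof}
For $\theta\in\Theta$ put $\theta_k=\theta$, and for $i<k$ let
$\theta_i(y_{<i},z)$ be $\Def_q\theta_{i+1}$, taken with respect to the
variable $y_i$. These are $N$-definable predicates, and
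$\theta_0(a)=\theta(b_{<k},a)$. By richness there is a large $r$ such that
$\Def_r\theta_{i+1}$ and $\Def_q\theta_{i+1}$ differ by less than $\eta/k$
everywhere, for all $\theta\in\Theta$ and $i<k$. Since
$e_i\models r|Nae_{<i}$, we have
$\abs{\theta_{i+1}(e_{\leq i},a)-\theta_i(e_{<i},a)}<\eta/k$. Now add these $k$
inequalities.
\end{proof}

The idea of the next proof is that a dependence of size greater than $\e$ is
witnessed by finitely many strict inequalities. So a dependence on a tuple that
is free over $N$ can be reproduced with a tuple from $N$, and this is what
tightness forbids.

\begin{proposition}\label{prop:dom}
Let $N$ be rich, $A\supseteq N$, and suppose that $\tp(c/A)$ is tight. Then for
every $b$, $b\da_NA$ implies $b\da_NAc$.
\end{proposition}

\begin{proof}
Assume $b\da_NA$ and put $q=\tp(b/N)$. By symmetry, transitivity and
Lemma~\ref{lem:basic}(ii), it is enough to prove $c\da^\e_Ab$ for every $\e>0$.
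Suppose that this fails for some $\e$. Let $F$ and $V$ be given for this $\e$
by the tightness of $\tp(c/A)$.

We first find a finite witness for the dependence. Let $(b_i)_{i<\kappa^+}$ be
a Morley sequence of $q$ over $A$, and let $\pi(x,y)=\tp(cb/A)$. We claim that
$$\bigcup_{i<\kappa^+}\bigl(\pi(x_i,b_i)\cup\{d(x,x_i)\leq\e\}\bigr)$$
is inconsistent. Indeed, suppose that $c^*$ and $(c_i)$ realise it. By local
character $c^*\da_{Ab_{<i}}b_i$ for some $i$, and as $b_i\da_Ab_{<i}$, we get
$c^*\da_Ab_i$. Thus $c_i\da^\e_Ab_i$, which is impossible because
$c_ib_i\equiv_Acb$.

By compactness and indiscernibility there are therefore $k\geq1$, a tuple
$a\in A$ and a formula $\varphi(x,y,z)$ with $\varphi(c,b,a)=0$, such that the
formula
$$\theta(y_{<k},z)=\inf_{x,x_0,\dots,x_{k-1}}\ \max_{i<k}\
\max\{\varphi(x_i,y_i,z),\,d(x,x_i)-\e\}$$
satisfies $\theta(b_{<k},a)>0$. After enlarging $a$ we may assume that $a$
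contains $F$, and that there is a formula $\chi(x,z)$ such that $\chi(c,a)=0$
and the open set defined by $\chi(x,a)<1$ lies in $V$. Replacing $\varphi$ by
$\max\{\varphi,\chi\}$ can only increase $\theta$. So we may assume that, for
all $c'$ and $e'$,
\begin{equation}\label{eq:inV}
\varphi(c',e',a)<1\quad\text{implies}\quad c'\da^\e_aA.
\end{equation}
Fix $\delta$ with $0<\delta<\theta(b_{<k},a)$. Note that $\delta<1$, and that
$\inf_x\varphi(x,b_0,a)=0$ since $b_0\equiv_Ab$.

Next we move the witness close to $N$. By Lemma~\ref{lem:morley} there is a
large $r\in S_y(N)$ such that a Morley sequence $(e_i)_{i<\omega}$ of $r$ over
$Na$ satisfies
\begin{equation}\label{eq:r}
\inf_x\varphi(x,e_0,a)<\delta/3\qquad\text{and}\qquad\theta(e_{<k},a)>\delta.
\end{equation}
Choose $\eta>0$ so that changing $y$ by less than $\eta$ changes
$\varphi(x,y,z)$ by at most $\delta/3$. Since $r$ is large, there are $e'\in N$
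and $e\equiv_ae_0$ with $d(e,e')<\eta$. By \eqref{eq:r} there is $c'$ with
$\varphi(c',e',a)<2\delta/3$. By \eqref{eq:inV} there is $c''$ with
$d(c',c'')\leq\e$ and $c''\da_aA$. As $e'\in A$, we have $c''\da_ae'$.

Replacing $e$ by a conjugate over $ae'$, we may assume $e\da_{ae'}c''$. This
preserves $e\equiv_ae_0$ and $d(e,e')<\eta$. We now have
$$c''\da_ae,\qquad d(c',c'')\leq\e,\qquad\varphi(c',e,a)<\delta.$$
Let $(e^*_i)_{i<\omega}$ be the image of $(e_i)_{i<\omega}$ under an
automorphism that fixes $a$ and sends $e_0$ to $e$. It is $a$-indiscernible, so
by Fact~\ref{fact:fork}(v) there is $c^*$ with $c^*e^*_i\equiv_ac''e$ for all
$i$. Hence there are $c_i$ with $d(c^*,c_i)\leq\e$ and
$\varphi(c_i,e^*_i,a)<\delta$. This gives
$\theta(e_{<k},a)=\theta(e^*_{<k},a)<\delta$, contradicting \eqref{eq:r}.
\end{proof}

\begin{thm}\label{thm:dom}
Let $T$ be superstable, $N$ a rich model and $A\supseteq N$. Then there is a
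model $N'\supseteq A$ which is dominated by $A$ over $N$, that is, for every
$b$, $b\da_NA$ implies $b\da_NN'$.
\end{thm}

\begin{proof}
We build a continuous increasing chain of sets, starting from $A$. At each step
we are given a consistent condition $\varphi(x,a)<s$ over the current set, and
we add a realisation of a tight type over that set which satisfies the
condition. Such a type exists by Lemma~\ref{lem:tight}. With the usual
bookkeeping every consistent condition of this form over the union $A'$ of the
chain is satisfied in $A'$. So by the Tarski--Vaught test the closure $N'$ of
$A'$ is a model. If $b\da_NA$, then induction along the chain, using
Proposition~\ref{prop:dom} and finite character, gives $b\da_NA'$ and hence
$b\da_NN'$.
\end{proof}

\section{Omitted types and Morley sequences}\label{sec:omit}

In this section $T$ is stable. For a model $N$, a set $A\subseteq N$ and a type
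$p\in S(N)$ we consider the following condition.
\begin{itemize}
\item[$(*)$] For all $n\geq1$, all $C\subseteq N$ with $\abs{C}\leq\kappa$ and
all $\eta>0$, there is $b\in N$ with $d(\tp(b/AC),p^{(n)}|AC)<\eta$.
\end{itemize}
Under the assumptions of section~\ref{sec:large}, Lemma~\ref{lem:large}(iv)
shows that $(*)$ holds whenever $p$ is $(\abs{A}+\kappa)$-large. In
section~\ref{sec:transfer} we will also meet it in a situation where we have no
control over the size of $A$.

\begin{lemma}\label{lem:chain}
Assume $(*)$ and let $q\in S_x(A)$. Then there are $C\subseteq N$ with
$\abs{C}\leq\kappa$ and an extension $q'\in S_x(AC)$ of $q$ such that $c\da_NJ$
for every $c\models q'$ and every Morley sequence $J$ of $p$ over $N$.
\end{lemma}

\begin{proof}
We first choose $C$ and $q'$ so that
\begin{equation}\label{eq:maxfork}
c\da_{AC}N\quad\text{for every }c\models q'.
\end{equation}
If this were impossible, then by finite character we could build continuous
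increasing chains of sets $C_\alpha\subseteq N$ of size $\leq\kappa$ and of
types $q_\alpha\in S_x(AC_\alpha)$ extending $q$, for $\alpha<\kappa^+$, such
that $q_{\alpha+1}$ forks over $AC_\alpha$. The union of the $q_\alpha$ would
contradict local character.

Let $c\models q'$. We show that $c\da_{AC}NJ$, which suffices. By finite
character we need to prove $eb\da_{AC}c$ for $e\in N$ and $b\models p^{(n)}$.
Let $\eta>0$. By $(*)$ there are $b'\in N$ and $b^*\equiv_{ACe}b$ with
$d(b',b^*)<\eta$. Let $\sigma$ be an automorphism that fixes $ACe$ pointwise
and sends $b^*$ to $b$. Since $\sigma^{-1}(c)\models q'$, \eqref{eq:maxfork}
gives $eb'\da_{AC}\sigma^{-1}(c)$, and so $e\sigma(b')\da_{AC}c$. As
$d(\sigma(b'),b)<\eta$, this shows $eb\da^\eta_{AC}c$. Since $\eta$ was
arbitrary, we are done by Lemma~\ref{lem:basic}(ii).
\end{proof}

\begin{definition}\label{def:uni}
We call a model $N$ \emph{unidimensional} if for all nonalgebraic $p,q\in S(N)$
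there are $c\models q$ and a Morley sequence $J$ of $p$ over $N$ such that
$c\nda_NJ$.
\end{definition}

\begin{corollary}\label{cor:realise}
If $N$ is unidimensional, $A\subseteq N$, and $(*)$ holds for some nonalgebraic
$p\in S(N)$, then $N$ realises every type over $A$.
\end{corollary}

\begin{proof}
Suppose that $N$ omits $q\in S(A)$, and take $q'$ from Lemma~\ref{lem:chain}.
Any extension of $q'$ to $N$ is nonalgebraic, and together with $p$ it
contradicts Definition~\ref{def:uni}.
\end{proof}

\begin{lemma}\label{lem:uniup}
Suppose that every subset of the model $N$ of size $\leq\kappa$ is contained in
a unidimensional model $M\subseteq N$. Then $N$ is unidimensional.
\end{lemma}

\begin{proof}
Given nonalgebraic $p,q\in S(N)$, choose a unidimensional $M\subseteq N$ over
which neither of them forks. The restrictions $p|M$ and $q|M$ are nonalgebraic,
so there are $c\models q|M$ and a Morley sequence $J$ of $p|M$ over $M$ with
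$c\nda_MJ$. We may assume $cJ\da_MN$. Then $c\models q$ and $J$ is a Morley
sequence of $p$ over $N$. Since $c\da_MN$, transitivity gives $c\nda_NJ$.
\end{proof}

\section{Using Ehrenfeucht--Mostowski models}\label{sec:em}

Here we obtain the stability assumptions of section~\ref{sec:large}. The first
half of the argument is Morley's. The second is a metric form of the pressing
down arguments used to derive superstability in the discrete case (compare
\cite[Chapter VIII]{Sh90} and \cite{SV}).

\begin{fact}\label{fact:em}
For every cardinal $\lambda\geq\kappa$ there are a model $E_\lambda$ of density
$\lambda$, a set of at most $\kappa$ terms, and for each $n$-ary term $t$ and
increasing $n$-tuple $\bar\imath$ from $\lambda$ a finite tuple
$t(\bar\imath)\in E_\lambda$, such that
\begin{itemize}
\item[(i)] every finite tuple of $E_\lambda$ is a limit of tuples of the form
$t(\bar\imath)$,
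\item[(ii)] the type of $t_1(\bar\imath_1)\dots t_m(\bar\imath_m)$ depends only
on the terms and on the order relations between the indices.
\end{itemize}
\end{fact}

This is the usual construction (see \cite[\S5]{SU} for a metric treatment).
Take a model containing an infinite $\e$-separated set, and view it as a
classical structure with a predicate for each condition $\varphi<s$, where
$\varphi$ ranges over a dense set of $\kappa$ formulas and $s$ is rational. Add
Skolem functions and form an Ehrenfeucht--Mostowski model with an
$\e$-separated skeleton indexed by $\lambda$. The predicates determine the
values of all formulas. Identifying points at distance $0$ and completing gives
$E_\lambda$.

For $X\subseteq\lambda$ let $E(X)$ be the closure of the set of elements that
occur in tuples $t(\bar\imath)$ with $\bar\imath$ from $X$. The \emph{position}
of $i<\lambda$ over $X$ consists of the least $j\in X\cup\{\lambda\}$ with
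$j\geq i$, together with the truth value of $i=j$. If two increasing tuples
$\bar\imath$ and $\bar\imath'$ have coordinatewise the same positions over $X$,
then $t(\bar\imath)\equiv_{E(X)}t(\bar\imath')$ by (ii).

\begin{proposition}\label{prop:em}
Let $\lambda>\kappa$, and suppose that every set of size $\leq\kappa^+$ can be
mapped elementarily into $E_\lambda$. Then $T$ is $\kappa$-stable and
superstable.
\end{proposition}

\begin{proof}
If $T$ is not $\kappa$-stable, there are a set $A$ of size $\leq\kappa$, some
$\e>0$, and $\kappa^+$ tuples whose types over $A$ are pairwise more than $2\e$
apart. We may assume that all of these lie in $E_\lambda$. Then
$A\subseteq E(X)$ for some $X$ of size $\leq\kappa$, so the tuples
$t(\bar\imath)$ realise at most $\kappa$ types over $A$. But each of our
$\kappa^+$ tuples is within $\e$ of one of them, a contradiction.

So $T$ is stable. Suppose that $a$ and $(F_n)_{n<\omega}$ form an $\e$-forking
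chain. For each strictly increasing finite sequence $s$ of ordinals below
$\kappa^+$, of length $n$, we define an elementary map $f_s$ with domain $F_n$.
For $\gamma\leq\kappa^+$ we write $B_\gamma$ for the union of the ranges of
those $f_s$ for which all entries of $s$ are below $\gamma$. Let $f_\emptyset$
be the identity. Proceeding by induction on $\gamma$, if $s$ has length $n+1$
and last entry $\gamma$, choose $f_s\supseteq f_{s\raj n}$ so that
$$f_s(F_{n+1})\da_{f_s(F_n)}B_\gamma.$$
The chain $(B_\gamma)$ is increasing and continuous, and
$\abs{B_\gamma}\leq\kappa$ for $\gamma<\kappa^+$.

Let $S$ be the set of ordinals $\delta<\kappa^+$ of cofinality $\omega$. For
$\delta\in S$ choose a strictly increasing cofinal sequence
$s_\delta:\omega\to\delta$, extend $\bigcup_nf_{s_\delta\raj n}$ to an
automorphism, and let $a_\delta$ and $F_{\delta,n}\subseteq B_\delta$ be the
images of $a$ and $F_n$ under it. We claim that
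\begin{equation}\label{eq:cofinal}
a_\delta\nda^\e_{B_\gamma}B_\delta\quad\text{for all }\gamma<\delta.
\end{equation}
Suppose instead that $d(a_\delta,b)\leq\e$ and $b\da_{B_\gamma}B_\delta$. Pick
$n$ with $s_\delta(n)\geq\gamma$. Then
$F_{\delta,n+1}\da_{F_{\delta,n}}B_\gamma$ by construction, and
$F_{\delta,n+1}\da_{F_{\delta,n}B_\gamma}b$ by the choice of $b$. Hence
$b\da_{F_{\delta,n}}F_{\delta,n+1}$, contradicting
$a_\delta\nda^\e_{F_{\delta,n}}F_{\delta,n+1}$.

We may assume that $B_{\kappa^+}$ and all the $a_\delta$ lie in $E_\lambda$.
Choose $b_\delta=t_\delta(\bar\imath_\delta)$ with
$d(a_\delta,b_\delta)\leq\e$, and a continuous increasing chain
$(X_\gamma)_{\gamma<\kappa^+}$ of subsets of $\lambda$ of size $\leq\kappa$ with
$B_\gamma\subseteq E(X_\gamma)$. For $\delta\in S$ the positions of
$\bar\imath_\delta$ over $X_\delta$ mention finitely many ordinals, and these
lie in $X_\beta\cup\{\lambda\}$ for some $\beta<\delta$. By Fodor's lemma
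$\beta$ is constant on a stationary set. There are then only $\kappa$
possibilities for the term and the positions, so these too are constant on a
stationary set $S'\subseteq S$.

If $\delta<\delta'$ are in $S'$, then $\bar\imath_{\delta'}$ has the same
positions over $X_\delta$ as over $X_{\delta'}$, because
$X_\beta\subseteq X_\delta\subseteq X_{\delta'}$. Hence
$b_\delta\equiv_{B_\delta}b_{\delta'}$. So
$\bigcup_{\delta\in S'}\tp(b_\delta/B_\delta)$ is a complete type over
$B_{\kappa^+}$, and by local character it does not fork over $B_\gamma$ for
some $\gamma<\kappa^+$. For $\delta\in S'$ above $\gamma$ we get
$b_\delta\da_{B_\gamma}B_\delta$, contradicting \eqref{eq:cofinal}.
\end{proof}

\section{Transferring saturation}\label{sec:transfer}

To apply Theorem~\ref{thm:dom} over an arbitrary model of density greater than
$\kappa$, we need to know that such a model is rich. We get this by passing to
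a saturated extension of a pair of models. Exact realisations of types cannot
be brought back from the extension, but approximations in the sense of
Definition~\ref{def:rich} can.

\begin{proposition}\label{prop:rich}
Assume that $T$ is superstable and $\kappa$-stable, and that every
$\kappa^+$-saturated model is unidimensional. Then every model $N$ with
$\norm{N}>\kappa$ is rich.
\end{proposition}

\begin{proof}
Let $q\in S_y(N)$, $\psi_1,\dots,\psi_m$ and $\eta$ be as in
Definition~\ref{def:rich}. By Lemma~\ref{lem:reflect} there is a nonalgebraic
$\kappa$-large $p\in S(N)$. Let $M\subseteq N$ be as in the same lemma, with
$\mu=\kappa$, chosen so that $p$ and $q$ do not fork over $M$ and the $\psi_j$
are $M$-definable. Then the predicates $\Def_q\psi_j$, and the predicates
$\Def_{p^{(n)}}\varphi$ for formulas $\varphi$ without parameters, are
$M$-definable.

Let $\cN$ be the expansion of $N$ by constants for a dense subset of $M$ and, in
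each sort, by a predicate $P$ for the distance to $M$. Let $\cN^*$ be a
$\kappa^+$-saturated elementary extension of $\cN$. We regard its reduct $N^*$
to the original language as a submodel of $\M$ containing $N$, and we let
$M^*\supseteq M$ be the zero set of $P$ in $\cN^*$. Since $P$ is a distance
predicate, we may quantify over its zero set \cite[\S9]{BBHU}: if $\xi$ is a
definable predicate of $\cN$, then so is $\sup_{z\in P}\xi$, and it computes the
supremum over $M$ in $\cN$ and the supremum over $M^*$ in $\cN^*$.

We claim that $(*)$ holds for the model $N^*$, the set $M^*$ and the type
$p|N^*$. Fix $n$. For a formula $\varphi(x,z,w)$ of the original language put
$$\widehat\varphi(x,w)=\sup_{z\in P}\,
\abs{\varphi(x,z,w)-\Def_{p^{(n)}}\varphi(z,w)}.$$
By Lemma~\ref{lem:large}(iv), for every $e\in N$ there are tuples of $N$
arbitrarily close to realisations of $p^{(n)}|Me$. So for any finitely many
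formulas $\varphi_1,\dots,\varphi_l$ we have
$$\sup_w\,\inf_x\,\max_{i\leq l}\widehat{\varphi_i}(x,w)=0$$
in $\cN$, and hence in $\cN^*$. Let $C\subseteq N^*$ have size $\leq\kappa$. By
saturation there is $b\in N^*$ with $\widehat\varphi(b,e)=0$ for all $\varphi$
and all $e\in C$. Then $b\models p^{(n)}|M^*C$, which proves the claim.

The model $N^*$ is $\kappa^+$-saturated and therefore unidimensional. By
Corollary~\ref{cor:realise} it realises $q|M^*$. Thus
$$\inf_y\,\max_{j\leq m}\,\sup_{z\in P}\,
\abs{\psi_j(y,z)-\Def_q\psi_j(z)}=0$$
holds in $\cN^*$, and hence in $\cN$. So there is $b\in N$ such that
$\abs{\psi_j(b,z)-\Def_q\psi_j(z)}\leq\eta/2$ for all $j$ and all $z\in M$. Let
$r$ be the nonforking extension of $\tp(b/M)$ to $N$. It is $\kappa$-large by
the choice of $M$. The $M$-definable predicates $\Def_r\psi_j$ and
$\Def_q\psi_j$ differ by at most $\eta/2$ on $M$, and hence everywhere, since
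$M$ is an elementary submodel of $\M$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $T$ be a complete continuous theory with a noncompact sort, and let
$\kappa=\abs{T}$ be uncountable. The following are equivalent.
\begin{itemize}
\item[(i)] $T$ is categorical in some density $\lambda>\kappa$.
\item[(ii)] For some $\lambda>\kappa$, every model of density $\lambda$ is
$\kappa^+$-saturated.
\item[(iii)] $T$ is superstable and $\kappa$-stable, and every model of density
$>\kappa$ is unidimensional.
\item[(iv)] Every model of density $>\kappa$ is saturated.
\item[(v)] $T$ is categorical in every density $\lambda>\kappa$.
\end{itemize}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii): Every set of size $\leq\kappa^+$ lies in a model of
density $\lambda$, and this model is isomorphic to $E_\lambda$. So $T$ is
superstable and $\kappa$-stable by Proposition~\ref{prop:em}. By
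Lemma~\ref{lem:exist}, with $\mu=\lambda$ and $\nu=\kappa$, and by
Lemma~\ref{lem:large}(v), $E_\lambda$ has a $\kappa^+$-saturated extension of
density $\lambda$. All models of density $\lambda$ are isomorphic to this one.

(ii)$\Rightarrow$(iii): The model $E_\lambda$ is $\kappa^+$-saturated, so
Proposition~\ref{prop:em} applies again, and $T$ is superstable and
$\kappa$-stable. In a model of density $>\lambda$, every subset of size
$\leq\kappa$ lies in a submodel of density $\lambda$. Hence every model of
density $\geq\lambda$ is $\kappa^+$-saturated. We proceed in three steps.

\emph{Step 1: every rich model $M$ of density $\leq\kappa$ is unidimensional.}
Let $p,q\in S(M)$ be nonalgebraic, and let $J$ be a Morley sequence of $p$ over
$M$ of length $\lambda$. By Theorem~\ref{thm:dom} there is a model
$M'\supseteq MJ$ dominated by $MJ$ over $M$. It has density $\geq\lambda$, so it
contains some $c\models q$. If $c\da_MJ$, then $c\da_MM'$, and so $c\in M$ by
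Fact~\ref{fact:fork}(vii). Since $q$ is nonalgebraic, we conclude that
$c\nda_MJ$.

\emph{Step 2: every $\kappa^+$-saturated model $N$ is unidimensional.} Let
$A\subseteq N$ have size $\leq\kappa$. By Corollary~\ref{cor:smallrich} there is
a rich model $M\supseteq A$ of density $\leq\kappa$. By saturation some
automorphism fixing $A$ pointwise moves $M$ into $N$, and the image is again
rich. Now apply Step~1 and Lemma~\ref{lem:uniup}.

\emph{Step 3: every model $N$ of density $>\kappa$ is $\kappa^+$-saturated.} By
Step~2 and Proposition~\ref{prop:rich}, $N$ is rich. By
Lemma~\ref{lem:reflect} there is a nonalgebraic $\kappa$-large $p\in S(N)$. Let
$A\subseteq N$ have size $\leq\kappa$ and let $q\in S(A)$. Then $(*)$ holds, so
we can take $C$ and $q'\in S(AC)$ from Lemma~\ref{lem:chain}. Let $J$ be a
Morley sequence of $p$ over $N$ of length $\lambda$, and use
Theorem~\ref{thm:dom} to find a model $N'\supseteq NJ$ dominated by $NJ$ over
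$N$. Since $\norm{N'}\geq\lambda$ and $\abs{AC}\leq\kappa$, some $c\in N'$
realises $q'$. By the choice of $q'$ we have $c\da_NJ$, hence $c\da_NN'$, and
hence $c\in N$. So $N$ realises $q$.

Steps 2 and 3 together give (iii).

(iii)$\Rightarrow$(iv): Let $\kappa\leq\mu<\norm{N}$. By
Lemma~\ref{lem:reflect} there is a nonalgebraic $\mu$-large type over $N$, so
$(*)$ holds for every $A\subseteq N$ of size $\leq\mu$. By
Corollary~\ref{cor:realise}, $N$ is $\mu^+$-saturated. As $\mu$ was arbitrary,
$N$ is saturated.

(iv)$\Rightarrow$(v) follows from the uniqueness of saturated models, and
(v)$\Rightarrow$(i) is trivial.
\end{proof}

We used that $\kappa$ is uncountable only through
Corollary~\ref{cor:smallrich}. For countable $T$, categoricity in one
uncountable density implies categoricity in all of them by \cite{BY05,SU}. So
there is no restriction on the language in the following.

\begin{corollary}\label{cor:main}
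A complete continuous theory $T$ which is categorical in some density character
greater than $\abs{T}$ is categorical in every density character greater than
$\abs{T}$.
\end{corollary}

\begin{remark}
In (iii) it is not enough to require that the $\kappa^+$-saturated models be
unidimensional. The familiar discrete example is the theory of $(\Z,+)$, which
is superstable, $2^{\aleph_0}$-stable and unidimensional in the classical
sense. Add constants for the elements of the model
$\Z\oplus\Q^{(2^{\aleph_0})}$, so that $\kappa=2^{\aleph_0}$. None of the models
$\Z\oplus\Q^{(\lambda)}$ is saturated, since their elements have only countably
many sequences of residues modulo the positive integers.
\end{remark}

\section{Examples: Hilbert spaces and the circle}\label{sec:ex}

We finish with two theories that satisfy the conditions of
Theorem~\ref{thm:main}. Neither is categorical in $\abs{T}$, so the conclusion
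cannot be extended down to $\abs{T}$. The first shows why dependence has to be
measured, and the second why tight types cannot be replaced by isolated ones.

\begin{example}
Let $T$ be the theory of the unit ball of a real Hilbert space with constants
for an orthonormal set of uncountable size $\kappa$, and let $H_0$ be the
closed span of the constants. By quantifier elimination \cite[\S15]{BBHU}, the
models of $T$ are the unit balls of the spaces $H_0\oplus H$, and they are
classified by the dimension of $H$, which can be any cardinal. So $T$ is
categorical in every $\lambda>\kappa$ but not in $\kappa$.

Write $P_A$ for the orthogonal projection onto the closed span of $A$ and
$H_0$. For a single element $a$ and $A\subseteq B$, we have $a\da_AB$ if and
only if $(P_B-P_A)a=0$ \cite[\S15]{BBHU}. The nearest point to $a$ in the
kernel of the projection $P_B-P_A$ is $a-(P_B-P_A)a$, which lies in the unit
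ball. Hence
$$a\da^\e_AB\quad\text{if and only if}\quad\norm{P_Ba-P_Aa}\leq\e,$$
where $\norm{\cdot}$ now denotes the norm. If the vectors $u_n$, $n\geq1$, are
orthonormal and orthogonal to $H_0$, then the type of $\sum_n2^{-n}u_n$ over
$\{u_n:n\geq1\}$ forks over every finite subset. So $T$ is superstable in the
sense of Definition~\ref{def:ss}, but exact forking is not well founded, and
the proof of Lemma~\ref{lem:tight} could not be run with $\e=0$.
\end{example}

\begin{example}
Let $\Circle$ be the circle group. Consider sets with the $\{0,1\}$-valued
metric, a free action of $\Circle$, given by one function symbol for each group
element, and a map $\chi$ into $\Circle$, given by two real predicates, such
that $\chi(gx)=g\chi(x)$. These structures are the models of a continuous
theory $T$ with $\abs{T}=2^{\aleph_0}$. The map $\chi$ identifies each orbit
with $\Circle$, so a model is determined by its number of orbits. Thus $T$ is
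categorical in every $\lambda>2^{\aleph_0}$ but not in $2^{\aleph_0}$. As it has
no compact models, it is complete.

Two elements with the same value of $\chi$ are conjugate by an automorphism. So
$S_1(\emptyset)$ is the circle, with its usual topology and the
$\{0,1\}$-valued metric. No type in it is isolated, and hence $T$ has no atomic
model. On the other hand every type over $\emptyset$ is tight, since we may
take $F=\emptyset$ in Definition~\ref{def:tight}.
\end{example}

\end{document}
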